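\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Mb}{\overline{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\ord}{ord}

\title{Divisors on $\overline{M}_{0,7}$ and a hyperk\"ahler fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

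\begin{document}

\begin{abstract}
We prove that a cyclic triple cover of the moduli space $\Mb_{0,7}$ is birational to a hyperk\"ahler fourfold, the Hilbert square of the K3 surface of Picard number 20 and discriminant 3. We use this to determine the effective cone of $\Mb_{0,7}$ modulo the 21 boundary divisors $D_{ij}$, or dually, all moving curve classes of canonical degree zero. The former cone is spanned by the orbits of two explicit divisors under pseudo-automorphisms, and the latter is a Weyl chamber of a Lorentzian lattice of rank 21.

We also obtain a Riemann--Roch formula, generators of the pseudo-automorphism group, and a smooth model of the cover on which $S_7\times\ZZ/3$ acts.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\Mb_{0,n}$ of stable rational curves with $n$ marked points is an iterated blow-up of projective space along linear subspaces \cite{Ka}. Its birational geometry is much less simple than this description suggests. Keel and Vermeire found effective divisors that are not equivalent to effective sums of boundary divisors \cite{Ve}, and many more were constructed in \cite{CT1,Op,DJ}. Hu and Keel asked whether $\Mb_{0,n}$ is a Mori dream space \cite{HK}. Castravet and Tevelev gave a negative answer for large $n$ \cite{CT2}, and Mullane showed that the effective cone is not polyhedral for $n\ge 8$ \cite{Mu}.

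The effective cone is known for $n\le 6$ \cite{HT1,Ca}. The first open case is $X=\Mb_{0,7}$, of Picard number 42. Here $-3K_X$ is the sum of the 21 boundary divisors $D_{ij}$, so every moving curve has non-positive canonical degree. The curves of degree zero form a face of the cone of moving curves, and the Mori fibre spaces produced by the minimal model program say nothing about this face. This singles out two problems.

\medskip
\noindent (a) Determine the moving curve classes $\gamma$ on $X$ with $K_X\cdot\gamma=0$. Equivalently, determine the effective cone of $X$ modulo the divisors $D_{ij}$.

\medskip
\noindent (b) Identify the variety that results when the divisors $D_{ij}$ are contracted.
\medskip

We solve both problems. The answer to (b) is that, up to isomorphism in codimension one, this variety is the quotient of a hyperk\"ahler fourfold by an automorphism of order three. In affine terms, the cover
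\begin{equation}\label{eq:cover}
t^3=\prod_{1\le i<j\le 6}(z_i-z_j)
\end{equation}
of $\PP^4=\PP(\CC^6/\CC)$ is birational to the Hilbert square of a K3 surface. The Beauville--Bogomolov form then becomes a pairing on the 35 boundary divisors $D_{ijk}$, given by the graph in which two triples are adjacent when they are disjoint. In terms of this pairing, the answer to (a) is a Weyl chamber with infinitely many walls. The walls fall into exactly two orbits under pseudo-automorphisms. One orbit contains the boundary divisor $D_{123}$ and the other contains a discriminant. We do not determine the whole 42-dimensional effective cone; see Remark \ref{rem:scope}.

The same analysis gives generators of the group of pseudo-automorphisms of $X$. By contrast, the regular automorphisms are only the permutations of the marked points \cite{BrM}.

The closest earlier result is a recent theorem of Braun \cite{Br}, who proved that $X$ has infinitely many rigid extremal divisors and hence is not a Mori dream space. Before that, Dutour Sikiri\'c and Jovinelly found many extremal divisors by computer \cite{DJ}, Moon carried out Mori's program for the $S_7$-invariant divisors \cite{Mo}, and He and Yang showed that the blow-up of $X$ at a very general point is not a Mori dream space \cite{HY}. Our theorem lists all extremal rays of negative square in the quotient cone, and shows that they span it. Two of our techniques come from elsewhere. The change of variables in \S\ref{ss:HK} is in the spirit of Anderson's evaluation of the Selberg integral \cite{An}, and the subdivision of the Weyl chamber by means of the Leech lattice is Borcherds's method \cite{Bo1,Bo2}.

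Section \ref{s:dim2} recalls the K3 surface that we need, and Section \ref{s:prep} collects notation and preliminary results. In Section \ref{s:inv} we construct an involution of $X$ from the Fano plane. The main theorem is stated in Section \ref{s:main} and proved in Section \ref{s:proof}. Section \ref{s:ex} contains an example, and Section \ref{s:sym} treats a smooth model of \eqref{eq:cover} that keeps the symmetry of the seven points. We work over $\CC$.

\section{Dimension 2}\label{s:dim2}

Vinberg \cite{Vi} studied the two K3 surfaces of Picard number 20 with discriminants 3 and 4. The second is birational to the double cover of $\Mb_{0,5}$ branched along the boundary. For seven points we need the first, in the form given by Shioda and Inose \cite{SI}.

Let $\zeta$ be a primitive cube root of unity, and let $g(u)=u^3-1$, with roots $\varepsilon_1,\varepsilon_2,\varepsilon_3$. Let $E$ be the elliptic curve $s^3=g(u)$, on which $\zeta$ acts by $s\mapsto\zeta s$. The quotient of $E\times E$ by $(\zeta,\zeta^{-1})$ has nine singular points of type $A_2$. Its minimal resolution $S$ is a K3 surface, with birational model and symplectic form
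$$w^3=g(u)g(v),\qquad \eta=\frac{du\wedge dv}{w^2}.$$
Let $\sigma$ be the automorphism $w\mapsto \zeta w$. Then $\sigma^*\eta=\zeta\eta$.

\begin{lemma}\label{lem:K3}
The lattice $\NS(S)$ has rank $20$ and discriminant $3$, and $\sigma$ acts trivially on it. The transcendental lattice $\mathsf T$ is the root lattice $A_2$. Its Hodge isometries form the cyclic group $\langle\sigma\rangle\times\{\pm1\}$.
\end{lemma}

\begin{proof}
The 18 exceptional curves and the classes of the fibres of the two projections are linearly independent, and $\sigma$ fixes each of these classes. So $\NS(S)$ has rank 20 and is fixed pointwise. Hence $\sigma$ acts trivially on $\mathsf T^*/\mathsf T\cong \NS(S)^*/\NS(S)$. On $\mathsf T$ it is a rotation of order three, so $(1-\sigma)\mathsf T^*\subset \mathsf T$ has index 3 in $\mathsf T^*$. The only even positive definite lattice of rank 2 and discriminant at most 3 is $A_2$. The Hodge isometries are its six rotations.
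\end{proof}

\section{Preparation}\label{s:prep}

\subsection{Notation and a pluricanonical form}
Let $X=\Mb_{0,7}$. For a set $I$ of two or three labels, $D_I$ is the boundary divisor on which the points in $I$ collide. We put
$$B=\sum_{i<j}D_{ij},\qquad X^\circ=X\setminus B.$$
A \emph{pseudo-automorphism} is a birational self-map that is an isomorphism in codimension one. These form the group $\PsAut(X)$.

Place the seventh point at infinity, so that $M_{0,7}$ is the space of distinct $z_1,\dots,z_6\in\CC$ modulo affine maps. Let $\mu$ be the contraction of $dz=dz_1\wedge\dots\wedge dz_6$ with the vector fields $\sum\partial_i$ and $\sum z_i\partial_i$. Then
$$\omega=\frac{\mu^{\otimes 3}}{\prod_{i<j\le 6}(z_i-z_j)}$$
is a rational 3-canonical form on $X$. For a prime divisor $F$ on any birational model of $X$, put $a(F)=1+\frac13\ord_F\omega$.

\begin{lemma}\label{lem:disc}
We have $a(D_{ij})=2/3$, and $a(F)=1$ for every other prime divisor $F$ on $X$. If $F$ is exceptional over $X$, then $a(F)\ge 4/3$. Consequently, a birational self-map that multiplies $\omega$ by a constant is a pseudo-automorphism.
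\end{lemma}

\begin{proof}
The form $\omega$ has no zeros or poles on $M_{0,7}$. Each boundary divisor arises from the linear subspace of $\PP^4$ on which $k$ of the points $z_1,\dots,z_6$ coincide, for some $2\le k\le 5$. This subspace has codimension $k-1$ and lies on $\binom k2$ of the hyperplanes $z_i=z_j$. So $a=k-1-\frac13\binom k2$, which is $\frac23,1,1,\frac23$ for $k=2,3,4,5$. Thus $\operatorname{div}\omega=-B$.

It follows that $a(F)$ is the log discrepancy of $F$ for the pair $(X,\frac13B)$. This is $\frac23$ of the log discrepancy for $(X,0)$ plus $\frac13$ of that for $(X,B)$. For exceptional $F$ the first is at least 2. The second is non-negative because $B$ has normal crossings. The last statement holds because the prime divisors on $X$ are exactly those with $a\le1$.
\end{proof}

\subsection{A lattice of rank 21}
Let $L=\Pic(X^\circ)/\text{torsion}$. Then $L_\RR$ is the quotient of $N^1(X)$ by the span of the $D_{ij}$. The letter $T$ always denotes a triple of labels. Define
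\begin{equation}\label{eq:form}
(D_T,D_{T'})=\begin{cases}-2&\text{if }T=T',\\ 1&\text{if }T\cap T'=\emptyset,\\0&\text{otherwise,}\end{cases}
\qquad\qquad h=\sum_T D_T .
\end{equation}
We write $q(v)=(v,v)$. Note that $(h,D_T)=2$ and $q(h)=70$.

The permutation representation of $S_7$ on triples is the sum $V_0\oplus V_1\oplus V_2\oplus V_3$ of non-isomorphic irreducibles of dimensions $1,6,14,14$. The adjacency operators of the relations $|T\cap T'|=k$ have the following well-known eigenvalues.
\begin{equation}\label{eq:table}
\begin{array}{c|rrrr}
 &V_0&V_1&V_2&V_3\\\hline
k=2&12&5&0&-3\\
k=1&18&-3&-3&3\\
k=0&4&-3&2&-1
\end{array}
\end{equation}

\begin{lemma}\label{lem:lattice}
The classes $D_T$ generate $L$, and \eqref{eq:form} defines an even form of signature $(1,20)$ on $L$. By $m(T)=(v,D_T)$, the vectors $v$ of the dual lattice $L^*$ correspond to the integer-valued functions $m$ on triples for which there are rational numbers $y_1,\dots,y_7$ with
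\begin{equation}\label{eq:pairs}
\sum_{T\supset\{i,j\}}m(T)=y_i+y_j\qquad(i\ne j).
\end{equation}
Put $Y=\sum y_i$. Then $2y_i\in\ZZ$, $y_i-y_j\in2\ZZ$, and
\begin{equation}\label{eq:q}
(v,h)=2Y,\qquad 12\,q(v)=Y^2+\sum_i y_i^2-4\sum_T m(T)^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\Pic(M_{0,7})=0$. Up to constants, the units on $M_{0,7}$ are the products $\prod (z_i-z_j)^{n_{ij}}$, over all seven points, with $\sum_jn_{ij}=0$ for each $i$. The divisor of such a unit on $X^\circ$ is $\sum n_{ij}\sum_{T\supset\{i,j\}}D_T$. These relations span $V_2$, and $m$ annihilates them exactly when \eqref{eq:pairs} holds. By \eqref{eq:table}, the matrix \eqref{eq:form} has the eigenvalues $2,-5,0,-3$ on $V_0,\dots,V_3$. This proves the first two statements.

Summing \eqref{eq:pairs} gives $\sum m(T)=2Y$ and $2\sum_{T\ni i}m(T)=5y_i+Y$. By \eqref{eq:pairs}, the numbers $2y_i$ and $y_i-y_j$ are integers, and the last equality shows that $y_i-y_j$ is even. Write $m=m_0+m_1+m_3$ with $m_k\in V_k$. Then
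\begin{equation}\label{eq:comp}
q(v)=\tfrac12|m_0|^2-\tfrac15|m_1|^2-\tfrac13|m_3|^2,\qquad m_1(T)=\tfrac14\sum_{i\in T}\big(y_i-\tfrac Y7\big).
\end{equation}
Here $|m_0|^2=\frac4{35}Y^2$ and $|m_1|^2=\frac58\big(\sum y_i^2-\frac17Y^2\big)$, and \eqref{eq:q} follows.
\end{proof}

\begin{lemma}\label{lem:short}
If $0\ne v\in L^*$ and $(v,h)=0$, then $q(v)\le-8/3$.
\end{lemma}

\begin{proof}
Since $Y=0$, all $y_i$ are even integers and $\sum y_i^2$ is a multiple of 8. We use \eqref{eq:comp}, with $m_0=0$.

Suppose $y=0$, and choose $T$ with $m(T)\neq0$. By inclusion and exclusion, for each of the eight subsets $A\subset T$ the sum of $m(T')$ over all $T'$ with $T'\cap T=A$ is $\pm m(T)$. So $|m_3|^2\ge8$.

If $\sum y_i^2=8$, then $y$ is a permutation of $(2,-2,0,0,0,0,0)$. In this case $|m_1|^2=5$, and $m_1$ is a half-integer on 20 triples, so $|m_3|^2\ge5$. If $\sum y_i^2=16$, then $y$ is a permutation of $(2,2,-2,-2,0,0,0)$. Now $|m_1|^2=10$, and $m_1$ is a half-integer on 16 triples, so $|m_3|^2\ge4$. If $\sum y_i^2\ge24$, then $|m_1|^2\ge15$. In all cases $-q(v)\ge 8/3$.
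\end{proof}

A \emph{root} of a lattice is a vector of square $-2$. Let $\cP\subset L_\RR$ be the half of the cone $\{q\ge0\}$ that contains $h$, and let $O^+(L)$ be the group of isometries preserving $\cP$. Let $W\subset O^+(L)$ be generated by the reflections in the roots. By Lemma \ref{lem:short}, $h$ is interior to a closed chamber $\cC\subset\cP$ of $W$.

\subsection{Hyperk\"ahler fourfolds}
Let $M$ be the Hilbert scheme of two points on $S$. It is simply connected and has a nowhere vanishing 4-form $\Omega$, which pulls back to $\eta_1\wedge\eta_2$ on $S\times S$. With respect to the Beauville--Bogomolov form $q_M$,
$$H^2(M,\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta,\qquad q_M(\delta)=-2,$$
where $2\delta$ is the class of the exceptional divisor of the Hilbert--Chow morphism \cite{Be}. By Lemma \ref{lem:K3}, $\NS(M)$ has signature $(1,20)$ and discriminant group $\ZZ/6$, and $\sigma$ acts trivially on it. We use the following results.

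\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \cite{Bou} Effective divisors without common components have non-negative pairing. The closed movable cone consists of the classes in the closed positive cone that pair non-negatively with every prime divisor. It is dual to the pseudo-effective cone.
\item \cite{HT2}, \cite[\S\S6, 9]{Ma} The closed movable cone is a chamber of the group generated by the reflections in the roots of $\NS(M)$. Its simple roots correspond bijectively to the prime divisors of negative square, the class of each such divisor being a positive multiple of its root.
\item \cite[\S\S1, 6, 9]{Ma} The group $\Bir(M)$ acts faithfully on $H^2(M,\ZZ)$. Its image consists of the Hodge isometries that preserve the movable cone and the orientation of positive $3$-spaces.
\item \cite{BM,BHT} The hyperplanes $e^\perp$, for $e\in\NS(M)$ with $q_M(e)=-10$ and $e/2\in H^2(M,\ZZ)^*$, cut the interior of the movable cone into the ample cones of the smooth hyperk\"ahler models of $M$.
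\item \cite{EGL} A line bundle of class $x$ on any such model has Euler characteristic $\binom{q_M(x)/2+3}{2}$.
\end{enumerate}
\end{theorem}

We also need Conway's theorem on the even unimodular lattice $\II$ of signature $(1,25)$.

\begin{theorem}\cite{Co}\label{thm:conway}
Each chamber of the reflection group of $\II$ contains a unique isotropic vector $\mathbf w\in\II$, its Weyl vector, such that the simple roots of the chamber are exactly the roots $r$ with $(r,\mathbf w)=1$.
\end{theorem}

\section{The Fano plane gives a pseudo-automorphism}\label{s:inv}

In this section the labels are residues modulo 7, and $\mathsf Q=\{1,2,4\}$. Each pair of labels is $\{i,i+s\}$ for unique $i$ and $s\in\mathsf Q$. We represent the points by vectors in $\CC^2$, with determinants $p_{ij}$. Thus $M_{0,7}$ is the set of skew arrays $(p_{ij})$ with non-zero off-diagonal entries that satisfy the Pl\"ucker relations, modulo the rescalings $p_{ij}\mapsto t_it_jp_{ij}$. Define
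$$K_0=p_{13}p_{26}p_{45}+p_{52}p_{34}p_{61},$$
and let $K_n$ be obtained by adding $n$ to all labels. If $z_2=0$ and $z_3=\infty$, then $K_0=z_4z_6-z_1z_5$. So $K_0$ is irreducible, and it vanishes when the pairs $\{1,5\},\{2,3\},\{4,6\}$ are in involution. Its zero locus is the pull-back of a Keel--Vermeire divisor. Put
\begin{equation}\label{eq:iota}
p'_{i,i+s}=K_{-i-2s}\;p_{-i,\,-i+s}\qquad(s\in\mathsf Q).
\end{equation}

The 35 triples consist of the Fano plane $\{n+\{3,5,6\}\}$, the Fano plane $\{n+\{1,2,4\}\}$, and 21 arithmetic progressions. Let $F_0$, $F_1$ and $N$ be the corresponding sums of divisors $D_T$. Let $F_2$ be the sum of the closures of the seven divisors $K_n=0$.

\begin{theorem}\label{thm:inv}
Formula \eqref{eq:iota} defines a pseudo-automorphism $\iota$ of $X$ of order two. It preserves $F_1$ and $N$, and exchanges $F_0$ and $F_2$. In $L$ we have
\begin{equation}\label{eq:rel}
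F_0-2F_1+F_2=2N,\qquad \iota^*h=3h-4F_0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $U\subset M_{0,7}$ be the open set where $\mathcal K=\prod_nK_n$ does not vanish. Rescaling $p$ by $(t_i)$ rescales $p'$ by $t'_i=t_{-i}t_{1-i}t_{2-i}t_{4-i}$, so \eqref{eq:iota} is compatible with rescaling. It commutes with doubling the labels, and it turns the shift $\tau\colon i\mapsto i+1$ into $\tau^{-1}$.

We first check the Pl\"ucker relations. For the labels $4,5,6,0$ we have
$$p'_{45}p'_{60}-p'_{46}p'_{50}+p'_{40}p'_{56}=K_6\,\big(K_1p_{34}p_{12}-K_5p_{35}p_{24}-K_0p_{04}p_{23}\big).$$
Take the vector $(1,0)$ for the label 3 and $(z_i,1)$ for the others, with $z_2=0$ and $z_4=1$. Then
$$K_0=z_6-z_1z_5,\quad K_1=z_6-z_5-z_0+z_0z_5,\quad K_5=z_6-z_0z_6+z_0z_1-z_1z_6 ,$$
and the bracket is $z_1K_1+K_5-(1-z_0)K_0=0$. By symmetry, the relation holds for all 21 four-term progressions. Every set of five labels contains three of these. A skew $5\times5$ matrix annihilates the vector of its signed $4\times 4$ Pfaffians, so if its off-diagonal entries are non-zero and three of the Pfaffians vanish, then so do the other two. Hence all Pl\"ucker relations hold on $U$.

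Next, $p'_{13}p'_{26}p'_{45}=K_1K_2K_4\,p_{52}p_{34}p_{61}$ and $p'_{52}p'_{34}p'_{61}=K_1K_2K_4\,p_{13}p_{26}p_{45}$. Therefore
$$K_n(p')=K_{-n}K_{1-n}K_{2-n}K_{4-n},\qquad p''_{ij}=\frac{\mathcal K}{K_iK_j}\,p_{ij},$$
and $\iota$ is an involution of $U$.

Let $P_s=\prod_ip_{i,i+s}$. Then $P_s(p')=\mathcal KP_s$ and $\mathcal K(p')=\mathcal K^4$. So $\iota$ fixes every monomial in $P_1,P_2,P_4,\mathcal K$ of degree zero. The ratio $\lambda=\iota^*\omega/\omega$ is a unit on $U$, hence a constant times a Laurent monomial in the $p_{ij}$ and $K_n$. Since $\tau$ multiplies $\omega$ by a constant, it does the same to $\lambda$. Thus $\lambda$ is a constant times a monomial in $P_1,P_2,P_4,\mathcal K$, and $\iota^*\lambda=\lambda$. As $\iota^2=1$, we get $\lambda^2=1$. By Lemma \ref{lem:disc}, $\iota$ is a pseudo-automorphism.

The form $K_0$ vanishes along a diagonal of two or three points only when these are three points, one from each of its pairs, and then it vanishes to order one. The eight triples in question are $124$; $356,134,245,126$; and $345,256,136$. Hence
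$$\operatorname{div}\frac{\mathcal K}{P_1P_2P_4}=F_0+F_2-2F_1-2N-B .$$
This gives the first relation in \eqref{eq:rel}. The function is $\iota$-invariant, so $\iota$ preserves $F_0+F_2$ and $F_1+N$. Among the $D_T$, the components of $N$ are those along which some $P_s/P_{s'}$ has a zero or a pole. So $\iota$ preserves $N$ and $F_1$. Since $\iota$ normalizes $\tau$, it either preserves or exchanges the two $\tau$-orbits $F_0$ and $F_2$. The cross-ratio $p'_{45}p'_{60}/(p'_{46}p'_{50})$ vanishes along $K_1=0$, so it exchanges them. Finally, $\iota^*h=h-F_0+F_2=3h-4F_0$.
\end{proof}

\section{Main Theorem}\label{s:main}

With $z_7=\infty$, put
$$G(x)=(x-z_1)(x-z_2)(x-z_3),\qquad H(x)=(x-z_4)(x-z_5)(x-z_6).$$
Let $D_{\rm disc}\subset X$ be the closure of the locus in $M_{0,7}$ where the discriminant of the quadratic polynomial $G-H$ vanishes.

By Lemma \ref{lem:lattice}, each of the following sets of triples defines a vector $v\in L^*$, with $m$ the indicator function of the set. The values in the table come from \eqref{eq:q}.
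$$\begin{array}{c|l|c|c|c}
\text{type}&\text{set of triples}&\text{number}&q(v)&Y\\\hline
\text{I}&\text{the lines of a Fano plane}&30&-7/6&7/2\\
\text{II}&\text{the faces of a six-vertex triangulation of }\RR\PP^2&84&-2/3&5\\
\text{III}&123,\ 456,\ ij7\ (i\le3<j\le6),\text{ up to }S_7&70&-1/2&11/2
\end{array}$$
The vectors of each type form one $S_7$-orbit. Let $\cD\subset\cP$ be the cone on which the 35 classes $D_T$ and these 184 vectors are non-negative. Let $\kappa$ be the reflection in one vector of type II. A \emph{moving curve class} is an element of the closed cone spanned by the curves that move in covering families.

\begin{theorem}\label{thm:main}
The following statements hold for $X=\Mb_{0,7}$.
\begin{itemize}
\item[(HK)] (Hyperk\"ahler cover) The fourfold $M$ is birational to the triple cover \eqref{eq:cover}. The quotient $M/\langle\sigma\rangle$ is isomorphic in codimension one to $X^\circ$, and the exceptional divisor of $M$ corresponds to $D_{\rm disc}$.

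\item[(QF)] (Quadratic form) Pull-back is an isometry from $L$, with the form \eqref{eq:form}, onto $\NS(M)$.

\item[(PA)] (Pseudo-automorphisms) The group $\PsAut(X)$ acts faithfully on $L$, with image the stabilizer $\Gamma\cong O^+(L)/W$ of $\cC$. It is generated by $S_7$, $\iota$ and $\kappa$, and $\Bir(M)\cong\ZZ/3\times\PsAut(X)$.

\item[(MC)] (Moving curves) The moving curve classes $\gamma$ with $K_X\cdot\gamma=0$ are exactly the functionals $(x,\,\cdot\,)$ with $x\in\cC$. The cone $\cC$ is the closure of the union of the $\Gamma$-translates of $\cD$, and the stabilizer of $\cD$ is $S_7$.

\item[(EC)] (Effective cone) The prime divisors on $X^\circ$ of negative square form exactly two orbits under $\PsAut(X)$, those of $D_{123}$ and $D_{\rm disc}$. The closed cone spanned by these two orbits is the closure of the image in $L_\RR$ of the effective cone of $X$.
\end{itemize}
\end{theorem}

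The theorem also computes spaces of sections.

\begin{corollary}\label{cor:RR}
Each $x\in L$ is the class of exactly three line bundles $\mathcal L_0,\mathcal L_1,\mathcal L_2$ on $X^\circ$. If $x\in\cC$ and $q(x)>0$, then
$$\sum_{k=0}^2h^0(X^\circ,\mathcal L_k)=\binom{q(x)/2+3}{2}.$$
\end{corollary}

\begin{proof}
By (HK), the $\mathcal L_k$ correspond to the three $\sigma$-linearizations of the line bundle of class $x$ on $M$, and the sum is the dimension of its space of sections. The proof of (QF) shows that $\cC$ is the closed movable cone of $M$. So $x$ is nef and big on some smooth model, by Theorem \ref{thm:known}(4). Now apply Kawamata--Viehweg vanishing and Theorem \ref{thm:known}(5).
\end{proof}

\begin{remark}\label{rem:scope}
Since $-3K_X\sim B$, statement (EC) describes the closed tangent cone of the effective cone at the anticanonical class. It does not say which multiples of the $D_{ij}$ can be subtracted from an effective class. In particular, the effective cone of $X$ may have further extremal rays, whose images in $L_\RR$ have non-negative square. We make no claim about these.
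\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

We begin with the birational map, and then treat the remaining statements by passing to $M$.

\subsection{Proof of (HK)}\label{ss:HK}
Both varieties will be compared with the four-dimensional torus
$$\mathbb T=\{\alpha\in(\CC^*)^6\mid \alpha_1\alpha_2\alpha_3=\alpha_4\alpha_5\alpha_6\}/\CC^* .$$
Let $\Theta$ be a non-zero invariant 4-form on $\mathbb T$, let $\Delta$ denote the Vandermonde product, and put
$$\omega_{\mathbb T}=\frac{\alpha_1\cdots\alpha_6}{\Delta(\alpha_1,\alpha_2,\alpha_3)\,\Delta(\alpha_4,\alpha_5,\alpha_6)}\;\Theta^{\otimes3}.$$
We write $\doteq$ for equality up to a non-zero constant factor.

\subsubsection{From seven points to the torus}
Write $G-H=c\,(x-x_1)(x-x_2)$, where $c=z_4+z_5+z_6-z_1-z_2-z_3$. Ordering the two roots and moving them to $x_1=0$ and $x_2=1$, we obtain the slice
$$\Sigma=\{z\mid G(0)=H(0),\ G(1)=H(1)\},$$
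taken inside the open set where $c\ne0$ and the $z_i$ are distinct and different from $0,1$. The map $\Sigma\to X$ has degree two, with covering involution $z_i\mapsto1-z_i$.

Put $\alpha_i=z_i/(z_i-1)$. The equations of $\Sigma$ become
$$\prod_{i\le3}\alpha_i=\prod_{i>3}\alpha_i,\qquad \prod_{i\le3}(\alpha_i-1)=\prod_{i>3}(\alpha_i-1).$$
If we replace a general solution $\alpha$ of the first equation by $\lambda\alpha$, the second becomes a linear equation for $\lambda\ne0$. So $\Sigma\to\mathbb T$ is birational, and $X$ is birational to the quotient of $\mathbb T$ by inversion.

We claim that $\omega\doteq\omega_{\mathbb T}$ on $\Sigma$. For functions $\varphi,\psi$ that cut out $\Sigma$, we write $dz/(d\varphi\wedge d\psi)$ for the residue 4-form on $\Sigma$. The two vector fields defining $\mu$, applied to $x_1$ and $x_2$, give a matrix of determinant $x_2-x_1=1$. Hence $\mu=\pm\, dz/(dx_1\wedge dx_2)$ on $\Sigma$. Let $\varphi_k=\log(G(k)/H(k))$ for $k=0,1$. Along $\Sigma$ we have
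$$d\varphi_0=\frac{c\,dx_1}{G(0)},\qquad d\varphi_1=-\frac{c\,dx_2}{G(1)},\qquad dz=\pm\,G(0)^2G(1)^2\bigwedge_i d\log\alpha_i .$$
Moreover $\varphi_0-\varphi_1=\log(\alpha_1\alpha_2\alpha_3/\alpha_4\alpha_5\alpha_6)$ is the equation of $\mathbb T$. The generator $\sum z_i(1-z_i)\partial_i$ of the scaling of $\alpha$ takes $\varphi_1$ to $c$. Therefore
$$\mu\doteq \frac{c^2}{G(0)G(1)}\cdot G(0)^2G(1)^2\cdot\frac{\Theta}{c}=c\,G(0)G(1)\,\Theta .$$
For the denominator of $\omega$, we use $H(z_i)=-c\,z_i(z_i-1)$ for $i\le3$. This gives
$$\prod_{i\le3<j}(z_i-z_j)\doteq c^3G(0)G(1),\qquad \Delta(z_1,z_2,z_3)\doteq G(1)^2\Delta(\alpha_1,\alpha_2,\alpha_3),$$
and likewise for $z_4,z_5,z_6$. Since $(G(0)/G(1))^2=\alpha_1\cdots\alpha_6$, the claim follows.

\subsubsection{From two points of $S$ to the torus}
For points $(u_1,v_1,w_1)$ and $(u_2,v_2,w_2)$ of $S$, put
\begin{equation}\label{eq:map}
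\alpha_i=w_2\,\frac{u_1-\varepsilon_i}{u_2-\varepsilon_i},\qquad \alpha_{3+i}=w_1\,\frac{v_2-\varepsilon_i}{v_1-\varepsilon_i}\qquad(i=1,2,3).
\end{equation}
Both triple products equal $g(u_1)g(v_2)$, so \eqref{eq:map} defines a rational map $S\times S\dashrightarrow\mathbb T$. The ratios $\alpha_1:\alpha_2:\alpha_3$ determine the five-point configuration $(\varepsilon_1,\varepsilon_2,\varepsilon_3,u_1,u_2)$, hence $u_1$ and $u_2$. In the same way we recover $v_1,v_2$, and then $w_1/w_2$. Thus $\mathbb T$ is birational to the quotient of $S\times S$ by the diagonal action of $\sigma$. Exchanging the two points replaces $\alpha_i$ by $w_1w_2/\alpha_i$, which is inversion on $\mathbb T$. Hence $M/\langle\sigma\rangle$ is birational to $X$.

From \eqref{eq:map} we compute
$$d\log\frac{\alpha_1}{\alpha_3}\wedge d\log\frac{\alpha_2}{\alpha_3}\doteq\frac{(u_1-u_2)\,du_1\wedge du_2}{g(u_1)g(u_2)},\qquad
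\frac{\alpha_1\alpha_2\alpha_3}{\Delta(\alpha_1,\alpha_2,\alpha_3)}\doteq\frac{g(u_1)g(u_2)}{(u_1-u_2)^3}.$$
The same formulas hold for $\alpha_4,\alpha_5,\alpha_6$ and $v_1,v_2$. Multiplying, we obtain
$$\omega_{\mathbb T}\doteq\frac{(du_1\wedge dv_1\wedge du_2\wedge dv_2)^{\otimes3}}{w_1^6w_2^6}=(\eta_1\wedge\eta_2)^{\otimes3}.$$
So $\omega$ pulls back to a constant multiple of $\Omega^{\otimes3}$. Since $\sigma^*\Omega=\zeta^2\Omega$, the field $\CC(M)$ is generated over $\CC(X)$ by a cube root of $\omega/\omega_0^{\otimes3}$, for any non-zero rational 4-form $\omega_0$ on $X$. This is the cover \eqref{eq:cover}.

\subsubsection{Comparison of divisors}
Let $\widetilde F$ be a divisorial valuation of $\CC(M)$, and let $F$ be its restriction to $\CC(X)$, with ramification index $e\in\{1,3\}$. Then
$$1+\ord_{\widetilde F}\Omega=e\cdot a(F).$$
The left side is 1 exactly when $\widetilde F$ is a prime divisor on $M$. In that case, Lemma \ref{lem:disc} forces $e=1$ and shows that $F$ is a prime divisor on $X^\circ$. Conversely, if $F$ is a prime divisor on $X^\circ$, then $\ord_F\omega=0$. So the cube root is unramified along $F$, and $\widetilde F$ is a prime divisor on $M$. Hence $M/\langle\sigma\rangle$ and $X^\circ$ are isomorphic in codimension one, and the cover is \'etale in codimension one.

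The exceptional divisor is the only prime divisor on $M$ at which $\CC(S\times S)/\CC(M)$ ramifies. This extension is the base change of $\CC(\Sigma)/\CC(X)$, which is obtained by adjoining a square root of the discriminant of $G-H$. On the locus of distinct $z_i$, the map $z\mapsto G-H$ is smooth, so the zero divisor of the discriminant is reduced. It is also non-empty. Therefore $D_{\rm disc}$ is irreducible and corresponds to the exceptional divisor. This proves (HK).

\subsection{Proof of (QF)}\label{ss:QF}
By (HK), $\Pic(X^\circ)$ is the group of $\sigma$-linearized line bundles on $M$. As $\sigma$ acts trivially on $\Pic(M)=\NS(M)$, every line bundle has exactly three linearizations. So pull-back identifies the groups $L$ and $\NS(M)$.

We next compare the symmetry groups. By (HK), a rational function on $X$ with poles only along $B$ is regular on $M$, hence constant. Thus $B$ is the only member of $|-3K_X|$. It follows that every pseudo-automorphism of $X$ multiplies $\omega$ by a constant, and so lifts to $\Bir(M)$. In the other direction, $\sigma$ is central in $\Bir(M)$, by Lemma \ref{lem:K3} and the faithfulness in Theorem \ref{thm:known}(3). So each element of $\Bir(M)$ descends to $X$. It multiplies $\omega$ by a constant, and Lemma \ref{lem:disc} applies. Therefore
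\begin{equation}\label{eq:groups}
\PsAut(X)=\Bir(M)/\langle\sigma\rangle .
\end{equation}

In particular $q_M$ is $S_7$-invariant. Let $b_k$ be the value of $q_M$ on $(D_T,D_{T'})$ when $|T\cap T'|=k$. By Theorem \ref{thm:known}(1), the integers $b_0,b_1,b_2$ are non-negative. The form vanishes on $V_2$, so \eqref{eq:table} gives $b_3=3b_1-2b_0$. Its eigenvalues on $V_0,V_1,V_3$ are then
$$2b_0+21b_1+12b_2,\qquad -5(b_0-b_2),\qquad -3(b_0-2b_1+b_2).$$
The signature is $(1,20)$, so the last two are negative, and $b_0\geq1$. Now $q_M$ has discriminant 6, while the discriminant of \eqref{eq:form} is a non-zero integer. Taking the ratio, we get
$$\tfrac12(2b_0+21b_1+12b_2)(b_0-b_2)^6(b_0-2b_1+b_2)^{14}\le6 .$$
This forces $b_1=b_2=0$, and then $b_0=1$. So $q_M=q$, which proves (QF).

The class $h$ is effective, has positive square, and pairs positively with each $D_T$. By Theorem \ref{thm:known}(1) it is movable, and by Theorem \ref{thm:known}(2) the closed movable cone of $M$ is $\cC$.

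\subsection{Proof of (PA) and (MC)}\label{ss:PA}
The lattice $H^2(M,\ZZ)$ is obtained by gluing $L$ and $\mathsf T$ along $\ZZ/3$. An element of $\Gamma$ acts on this group by a sign. Hence it extends, by the same sign on $\mathsf T$, to a Hodge isometry, and any other extension differs from this one by a power of $\sigma$. All these extensions preserve the orientation of positive 3-spaces. By Theorem \ref{thm:known}(3) and \eqref{eq:groups},
$$\Bir(M)\cong\langle\sigma\rangle\times\Gamma,\qquad \PsAut(X)\cong\Gamma .$$

By \cite{BDPP}, the moving curve classes are the functionals that are non-negative on all effective divisors. Since $-3K_X\sim B$, such a functional vanishes on $K_X$ exactly when it vanishes on all $D_{ij}$, that is, when it comes from $L_\RR$. By (HK), the image of the effective cone of $X$ in $L_\RR$ is the effective cone of $M$, whose dual is $\cC$. This proves the first statement of (MC). It remains to subdivide $\cC$.

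\subsubsection{Induced chambers}
Let $R$ be the negative definite root lattice $A_5$, with simple roots $r_1,\dots,r_5$. Define $\varpi_i\in R^*$ by $(\varpi_i,r_j)=\delta_{ij}$, and let $\varrho=\sum\varpi_i$. All the pairings $(\varpi_i,\varpi_j)$ are negative, and
$$q(\varpi_i)=-\tfrac{i(6-i)}6,\qquad(\varpi_i,\varrho)=-\tfrac{i(6-i)}2,\qquad q(\varrho)=-\tfrac{35}2 .$$
A vector $v$ of type I has square $-7/6$, so it generates $L^*/L\cong\ZZ/6$. Adjoining the vector $v+\varpi_1$, of square $-2$, to $L\oplus R$ therefore gives the lattice $\II$. Every isometry of $L$ extends to $\II$, by $\pm1$ on $R$. We write $r=r_L+r_R$ for the components of a vector.

The hyperplanes $r_L^\perp$, for the roots $r\in\II\setminus R$, cut $\cP$ into \emph{induced chambers}. The group $O^+(L)$ permutes them, and the interior of $\cC$ is tiled by some of them. Let $x$ be interior to an induced chamber $\mathcal A$. For small $\epsilon>0$, the point $x+\epsilon\varrho$ lies in a chamber of $\II$ that meets $\cP$ in $\mathcal A$ and has $r_1,\dots,r_5$ among its simple roots. Its Weyl vector is therefore $\mathbf w=\mathbf w_L+\varrho$, with $q(\mathbf w_L)=35/2$. If $r$ is any other simple root, then $r_R$ is a non-negative integer combination of the $\varpi_i$. Hence
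\begin{equation}\label{eq:height}
(\mathbf w_L,r_L)=1-(\varrho,r_R)\ge1 ,
\end{equation}
so $\mathbf w_L$ is interior to $\mathcal A$. The same holds with $-\varrho$ in place of $\varrho$.

By Lemma \ref{lem:short}, $h$ is interior to an induced chamber $\mathcal A_0$. The alternating group on seven letters is perfect, so it acts trivially on $L^*/L$, and its action extends to $\II$ by the identity on $R$. It fixes $h+\epsilon\varrho$, hence also the corresponding Weyl vector. So $\mathbf w_L$ is a positive multiple of $h$, and comparing squares gives $\mathbf w_L=h/2$. In particular every $D_T$ is a simple root, by Theorem \ref{thm:conway}.

\subsubsection{The facets of $\mathcal A_0$}
Let $r\notin R$ be a simple root other than the $D_T$, and let $v=r_L$. If $q(v)\ge0$, then $v\in\cP$ by \eqref{eq:height}, and $r$ imposes no condition on $\cP$. So assume $q(v)<0$, that is, $q(r_R)>-2$. Then $r_R$ is $0$ or one of the $\varpi_i$. By \eqref{eq:height},
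$$\big(Y,\,q(v)\big)\in\big\{(1,-2),\ (\tfrac72,-\tfrac76),\ (5,-\tfrac23),\ (\tfrac{11}2,-\tfrac12)\big\}.$$
Distinct simple roots pair non-negatively, so $m\ge0$, and $y_i+y_j\ge0$ by \eqref{eq:pairs}. Let $t=\min y_i$. Then $Y\equiv7t\pmod{2\ZZ}$ by Lemma \ref{lem:lattice}. Also $Y\ge7t$ if $t\ge0$, and $Y\ge5|t|$ if $t<0$. There are four cases, which we describe up to permutation of the labels.

(Case 1) $Y=1$. Then $t$ is an odd integer, so $Y\ge5$. This case does not occur.

(Case 2) $Y=7/2$. Then $t\equiv\frac12\pmod{2\ZZ}$, so all $y_i=\frac12$. Each pair lies in exactly one triple of the support of $m$, with multiplicity one. So $v$ has type I.

(Case 3) $Y=5$. Then $t$ is odd, so $y=(1,\dots,1,-1)$. By \eqref{eq:q}, $\sum m(T)^2=10=\sum m(T)$. Thus $m$ is the indicator function of ten triples on six labels that cover each pair twice. The link of each label is a pentagon, so these triples form the six-vertex triangulation of $\RR\PP^2$. So $v$ has type II.

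(Case 4) $Y=11/2$. Again $t=\frac12$, so $y=(\frac12,\dots,\frac12,\frac52)$. Each pair in $\{1,\dots,6\}$ is covered once, and the triples containing 7 form a 3-regular graph on $\{1,\dots,6\}$. The six remaining edges are covered by triples, so they form two disjoint triangles. So $v$ has type III.

Conversely, let $v$ have type I, II or III. There is an $i$ with $v+\varpi_i\in\II$. As $\II$ is even, $i\in\{1,5\}$ for type I, $i\in\{2,4\}$ for type II, and $i=3$ for type III. In each case $r=v+\varpi_i$ is a root with $(r,\mathbf w)=1$, hence a simple root. We conclude that $\mathcal A_0=\cD$. We also see that $3v\in L$ for type II, and that $2v$ is a root of $L$ for type III.

Each of the 219 vectors $v=r_L$ defines a facet of $\cD$. Indeed, the projection of $h$ to $v^\perp$ is $x_v=h+\lambda v$ with $\lambda>0$. For every simple root $r'\notin R$ different from $r$, we have
$$(v,r'_L)=(r,r')-(r_R,r'_R)\ge0 ,$$
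and therefore $(x_v,r')>0$.

\subsubsection{Crossing the facets}
The facets given by the $D_T$ and by type III are orthogonal to roots of $L$, so they lie on the boundary of $\cC$. The vectors of types I and II are not proportional to roots, since $12/7$ and $3$ are not squares. So the induced chambers across these facets lie in $\cC$. We show that they are translates of $\cD$.

For $v$ of type II, the reflection $x\mapsto x+3(x,v)v$ preserves $L$, because $3v\in L$. It takes $\cD$ to its neighbour across $v^\perp$. In particular $\kappa\in\Gamma$.

For type I, it is enough to treat the Fano plane of $F_0$. Any two of its lines meet, and every other triple is disjoint from exactly one line. So its vector is $v=(h-2F_0)/6$. The simple roots orthogonal to $x_v$ are $r_1,\dots,r_5$ and $r$, and they form a diagram $A_6$ with $r$ at one end. The longest element of the corresponding Weyl group takes our chamber of $\II$ to a chamber that meets $\cP$ in the neighbour $\cD'$ of $\cD$ across $v^\perp$. It takes $\mathbf w$ to the sum of $\mathbf w$ and all positive roots of $A_6$. Six of these roots involve $r$, each with coefficient one. By the statement following \eqref{eq:height}, the point $h/2+6v$ is interior to $\cD'$. On the other hand, \eqref{eq:rel} gives
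$$\iota^*h=3h-4F_0=h+12v .$$
Hence $\iota^*\cD=\cD'$.

Any two induced chambers in $\cC$ are joined by a chain of neighbours in $\cC$. So the subgroup generated by $S_7$, $\iota$ and $\kappa$ permutes them transitively. An isometry that preserves $\cD$ permutes the $D_T$, since these are the only facet normals that are roots $r$ with $r/2\notin L^*$. It therefore induces an automorphism of the Kneser graph on triples, and the automorphism group of this graph is $S_7$. So the stabilizer of $\cD$ is $S_7$, and $S_7$, $\iota$, $\kappa$ generate $\Gamma$. This completes the proof of (PA) and (MC).

\subsection{Proof of (EC)}
Distinct prime divisors on $M$ cannot have the same class of negative square, by Theorem \ref{thm:known}(1). Since $\sigma$ acts trivially on $L$, the prime divisors of negative square on $M$ are $\sigma$-invariant. They therefore correspond bijectively to those on $X^\circ$. By Theorem \ref{thm:known}(2), they also correspond to the simple roots of $\cC$.

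By \S\ref{ss:PA}, every simple root of $\cC$ is $\Gamma$-equivalent to $D_{123}$ or to $2v$ with $v$ of type III. So there are at most two orbits. The divisor $D_{\rm disc}$ corresponds to the simple root $\delta$. We have $\delta/2\in L^*$, while $(D_{123},D_{456})=1$. So $D_{123}$ and $D_{\rm disc}$ lie in different orbits.

Let $\mathcal E$ be the closed cone spanned by the simple roots. It contains every root $r$ with $(r,h)>0$. Let $e\in L\cap\cP$ be a non-zero isotropic vector. Choose a root $r$ with $(r,e)>0$, and a vector $u\in L$ with $(u,e)=0$ and $q(u)<0$. The vectors
$$r+n(r,e)\,u-\Big(n(r,u)+\tfrac{n^2}{2}\,q(u)(r,e)\Big)e\qquad(n\in\ZZ)$$
are roots, and their rays converge to the ray of $e$. Hence $e\in\mathcal E$. The lattice $L$ is indefinite of rank 21, so rational isotropic rays are dense in the boundary of $\cP$. Thus $\cP\subset\mathcal E$, and the dual cone of $\mathcal E$ is $\cC$. By Theorem \ref{thm:known}(1), $\mathcal E$ is the pseudo-effective cone of $M$. This proves (EC) and completes the proof of Theorem \ref{thm:main}.\qed

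\section{Example}\label{s:ex}

\begin{example}
We write down infinitely many walls of $\cC$. Let $\nu$ be the permutation $i\mapsto-i$, and let $\phi=\iota\nu$. The permutation $\nu$ exchanges $F_0$ and $F_1$ and preserves $N$. By Theorem \ref{thm:inv}, $\phi$ takes $F_0$ to $F_1$, takes $F_1$ to $F_2$, and preserves $N$. Put $F_k=\phi_*^kF_0$. Applying $\phi_*$ repeatedly to \eqref{eq:rel}, we get
$$F_k=F_0+k(F_1-F_0)+k(k-1)N\qquad\text{in }L.$$
Each $F_k$ is a sum of seven prime divisors of square $-2$, permuted transitively by $\tau$. Each of them has pairing
$$2+6k(k-1)=2,\ 2,\ 14,\ 38,\ 74,\ \dots$$
with $h$. The first two values belong to boundary divisors and the third to Keel--Vermeire divisors. The rays of the $F_k$ converge to the ray of $N$, and $q(N)=0$. In particular the effective cone of $X$ is not polyhedral, in agreement with \cite{Br}.
\end{example}

\section{A symmetric model}\label{s:sym}

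The birational map of \S\ref{ss:HK} depends on the partition $123\,|\,456\,|\,7$, and most permutations act on $M$ only birationally. We now show that another smooth model carries the whole symmetry. Symplectic actions of the alternating group $\mathfrak A_7$ on fourfolds of this deformation type occur in the lattice-theoretic classification of H\"ohn and Mason \cite{HM}, and their non-symplectic extensions were studied by Wawak \cite{Wa}. The following theorem realizes such an action by permuting points on a line.

\begin{theorem}
The cover \eqref{eq:cover} has a smooth hyperk\"ahler model $M'$ on which $h=\sum_TD_T$ is ample. The automorphism group of the polarized manifold $(M',h)$ is $S_7\times\ZZ/3$, and $\mathfrak A_7$ acts symplectically. Moreover $q(h)=70$ and $h^0(M',h)=703$.
\end{theorem}

\begin{proof}
The class $h$ is interior to $\cC$. If $e$ is a class as in Theorem \ref{thm:known}(4), then $e/2\in L^*$ has square $-5/2$. By Lemma \ref{lem:short}, $e$ is not orthogonal to $h$. So $h$ is ample on some smooth model $M'$. A birational self-map of $M'$ that fixes an ample class is regular. Hence the automorphism group of $(M',h)$ is the stabilizer of $h$ in $\Bir(M)\cong\ZZ/3\times\Gamma$. An element of $\Gamma$ fixing $h$ preserves $\cD$, so this stabilizer is $\ZZ/3\times S_7$, by (MC). The group $\mathfrak A_7$ is perfect, so it fixes the symplectic form. Finally, $h^0(M',h)=\binom{38}{2}=703$ by Kodaira vanishing and Theorem \ref{thm:known}(5).
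\end{proof}

\end{document}
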